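\documentclass[a4paper,12pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsfonts,amsmath,amsthm,amssymb}

\title{\textsc{Hilbert space embeds coarsely and uniformly into every infinite-dimensional superreflexive space}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\maketitle

\begin{abstract}
We construct analogues of the Mazur map from $\ell_2$ into an arbitrary infinite-dimensional superreflexive Banach space $X$. As a consequence, $X$ contains a bi-Lipschitz copy of a snowflake of $\ell_2$, so that $\ell_2$ embeds both coarsely and uniformly into $X$.
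\end{abstract}

\section{\textsc{Introduction}}

Coarse and uniform embeddings compare two metric spaces at large and at small distances respectively. They are defined as follows.

\begin{df}
For a map $f$ between metric spaces and for $t>0$, set
\[
\rho_f(t)=\inf_{d(a,b)\geq t}d(f(a),f(b)),\qquad
\omega_f(t)=\sup_{d(a,b)\leq t}d(f(a),f(b)).
\]
The map $f$ is a \emph{coarse embedding} if $\omega_f(t)<\infty$ for all $t$ and $\rho_f(t)\to\infty$ as $t\to\infty$. It is a \emph{uniform embedding} if $\rho_f(t)>0$ for all $t$ and $\omega_f(t)\to0$ as $t\to0$.
\end{df}

The books \cite{BL} and \cite{BaL} give an account of these notions for Banach spaces.

By Dvoretzky's theorem, every infinite-dimensional Banach space $X$ contains almost isometric copies of all finite-dimensional Euclidean spaces. This led to the question whether $X$ must contain a coarse copy of the whole of $\ell_2$. Nowak \cite{No} proved that it does when $X=\ell_p$. Ostrovskii \cite{Os} extended this to spaces with an unconditional basis and finite cotype, by means of the generalized Mazur maps of Odell and Schlumprecht \cite{OS}. The general answer is negative: Baudier, Lancien and Schlumprecht \cite{BLS} showed that $\ell_2$ does not embed coarsely into Tsirelson's original space. That space is reflexive, but it is far from having a uniformly convex norm.

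\begin{df}\label{dfuc}
Let $2\leq q<\infty$. A Banach space $X$ is \emph{$q$-uniformly convex} if there is a constant $c>0$ such that
\[
\Big\|\frac{x+y}{2}\Big\|^q+c\,\|x-y\|^q\leq\frac{\|x\|^q+\|y\|^q}{2}\qquad\text{for all }x,y\in X.
\]
\end{df}

By the theorems of Enflo \cite{En} and Pisier \cite{Pi}, a Banach space is superreflexive if and only if it has an equivalent norm which is $q$-uniformly convex for some $q$.

The work \cite{BLS} left open whether $\ell_2$ embeds coarsely into every infinite-dimensional superreflexive space. As far as we know, neither this problem nor its uniform analogue has been solved since. Ostrovskii's theorem does not cover it, because a superreflexive space need not contain an unconditional basic sequence \cite{Fe}. We answer both questions.

\begin{thm}\label{thm1}
Let $X$ be an infinite-dimensional superreflexive Banach space. There is a map $f:\ell_2\to X$ which is both a coarse and a uniform embedding.
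\end{thm}

Thus a metric space embeds coarsely (or uniformly) into all infinite-dimensional superreflexive spaces exactly when it does so into $\ell_2$. The embeddings that we obtain are in fact of a more restrictive kind.

\begin{df}
Let $0<\alpha\leq1$. The \emph{$\alpha$-snowflake} of a metric space $(A,d)$ is the metric space $(A,d^\alpha)$.
\end{df}

Albiac and Baudier \cite{AB} proved that the $\frac2q$-snowflake of $\ell_2$ has a bi-Lipschitz embedding into $\ell_q$ for $q>2$. This exponent cannot be increased, by a theorem of Kalton and Randrianarivony \cite{KR} (see \cite{Ba}). It turns out that uniform convexity alone gives every smaller exponent.

\begin{thm}\label{thm2}
Let $X$ be an infinite-dimensional $q$-uniformly convex Banach space, and let $0<\alpha<2/q$. There are a map $f:\ell_2\to X$ and a constant $C$ such that
\[
\|a-b\|_2^{\alpha}\leq\|f(a)-f(b)\|\leq C\,\|a-b\|_2^{\alpha}\qquad\text{for all }a,b\in\ell_2.
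\]
\end{thm}

The example of $\ell_q$ shows that the threshold $2/q$ is optimal for each $q$. The construction also has a linear consequence, valid without any convexity assumption.

\begin{thm}\label{thm3}
For every infinite-dimensional real Banach space $X$, the space $\ell_2$ is linearly isometric to a quotient of a closed subspace of $X\oplus_2X^*$.
\end{thm}

Our proof shares the use of Mazur maps with the method by which Olivier \cite{Ol}, following Bader, Furman, Gelander and Monod \cite{BFGM}, studies property $(T)$ on non-commutative $L_p$-spaces. There a problem is transported between a Banach space and a Hilbert space by the Mazur map, which is uniformly continuous on spheres. The known Mazur maps come from a functional calculus, a lattice structure \cite{OS} or a complex interpolation scale \cite{Da}, and none of these is available for a general $X$. Our substitute has a parallel in the observation in Section 2 of \cite{Ol} that Mazur maps compose, and that the duality map of $L_p$ is one of them up to taking adjoints. Hence the duality map factors through $L_2$. The duality map $J$ exists in every Banach space, and we use it to \emph{define} a Mazur map $M:\ell_2\to X$, as a solution of
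\begin{equation}\label{eqM}
\la M(a)-M(b),\,JM(a)-JM(b)\ra=\|a-b\|_2^2 .
\end{equation}

We solve \eqref{eqM} one point at a time, using Minty's description of maximal monotone sets as Lipschitz graphs \cite{Mi}. We then transport Schoenberg's Gaussian maps \cite{Sc} to $X$ and add them over all scales, as in the constructions of Assouad \cite{As}, Dadarlat and Guentner \cite{DG} and Nowak \cite{No}. Those constructions keep scales apart by means of direct sums, whereas $X$ may be hereditarily indecomposable. We replace direct sums by a triangular orthogonality relation between infinitely many solutions of \eqref{eqM}.

Section 2 contains the finite-dimensional result on the duality map on which the paper rests. The Mazur maps are built in Section 3. Theorems \ref{thm1} and \ref{thm2} are proved in Section 4, and Theorem \ref{thm3} in Section 5.

\section{\textsc{Some properties of the duality map}}

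All spaces are real; in Theorems \ref{thm1} and \ref{thm2}, a complex space may be regarded as a real one. From now on, the norm and the inner product of a Hilbert space are written $|\cdot|$ and $(\cdot\,|\,\cdot)$. The pairing between a normed space and its dual is written $\la\cdot,\cdot\ra$. We fix $2\leq q<\infty$.

\begin{df}
Let $X$ be a normed space. The \emph{duality map} of $X$ assigns to $x\in X$ the non-empty set
\[
J(x)=\{x^*\in X^*\ :\ \|x^*\|=\|x\|^{q-1},\ \la x,x^*\ra=\|x\|^q\}.
\]
Its graph is denoted by $\Gamma_X=\{(x,x^*)\in X\times X^*: x^*\in J(x)\}$.
\end{df}

We use the standard fact that $J$ is the subdifferential of the convex function $\frac1q\|\cdot\|^q$. In other words, $x^*\in J(x)$ if and only if
\begin{equation}\label{eqsub}
\|y\|^q\geq\|x\|^q+q\la y-x,x^*\ra\qquad\text{for all }y\in X.
\end{equation}
On $X\times X^*$ we consider the quadratic form and the associated symmetric bilinear form
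\[
Q(x,x^*)=\la x,x^*\ra,\qquad
B\big((x,x^*),(y,y^*)\big)=\tfrac12\big(\la x,y^*\ra+\la y,x^*\ra\big).
\]
Orthogonality in $X\times X^*$ always refers to $B$. The set $\Gamma_X$ is closed, and $Q(x,x^*)=\|x\|^q$ on $\Gamma_X$. Consequently, for a finite-dimensional normed space $E$,
\begin{equation}\label{eqcpt}
\{z\in\Gamma_E: Q(z)\leq R\}\ \text{ is compact for every }R\geq0.
\end{equation}

The first lemma is classical.

\begin{lem}\label{lemmon}
Let $z=(x,x^*)$ and $z'=(y,y^*)$ belong to $\Gamma_X$. Then $Q(z-z')\geq0$. If $X$ is $q$-uniformly convex with constant $c$, then
\[
Q(z-z')\geq\kappa\,\|x-y\|^q,\qquad\text{where }\kappa=4c/q.
\]
\end{lem}

\begin{proof}
Put $m=(x+y)/2$. By \eqref{eqsub},
\[
\|m\|^q\geq\|x\|^q+\tfrac q2\la y-x,x^*\ra
\quad\text{and}\quad
\|m\|^q\geq\|y\|^q+\tfrac q2\la x-y,y^*\ra.
\]
Adding these inequalities gives
\[
\tfrac q2\,Q(z-z')\geq\|x\|^q+\|y\|^q-2\|m\|^q.
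\]
The right-hand side is non-negative by convexity. In the $q$-uniformly convex case it is at least $2c\|x-y\|^q$.
\end{proof}

The next lemma is Minty's argument \cite{Mi}. We include the proof because we need it for an arbitrary orthogonal decomposition.

\begin{lem}\label{lemminty}
Let $E$ be a finite-dimensional normed space. Let $E\times E^*=Z_+\oplus Z_-$ be an orthogonal decomposition such that $Q$ is positive definite on $Z_+$ and negative definite on $Z_-$. Then there is a continuous map $T:Z_+\to Z_-$ such that
\[
\Gamma_E=\{v+T(v): v\in Z_+\}.
\]
\end{lem}

\begin{proof}
Equip $Z_+$ and $Z_-$ with the Euclidean norms $Q^{1/2}$ and $(-Q)^{1/2}$. Writing $z=z_++z_-$, we have $Q(z)=|z_+|^2-|z_-|^2$. By Lemma \ref{lemmon},
\[
|z_--z'_-|\leq|z_+-z'_+|\qquad\text{for }z,z'\in\Gamma_E.
\]
So $\Gamma_E$ is the graph of a $1$-Lipschitz map from a subset of $Z_+$ to $Z_-$. By Kirszbraun's theorem (see \cite[Chapter 1]{BL}), this map has a $1$-Lipschitz extension $T:Z_+\to Z_-$.

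It remains to show that every point $(y,y^*)=v+T(v)$ lies in $\Gamma_E$. Since $T$ is $1$-Lipschitz,
\begin{equation}\label{eqrel}
\la x-y,x^*-y^*\ra\geq0\qquad\text{for all }(x,x^*)\in\Gamma_E.
\end{equation}
Identify $E^*$ with $E$ by means of an auxiliary inner product, with norm $|\cdot|_0$. Let $x$ minimize the coercive convex function
\[
u\mapsto\tfrac1q\|u\|^q+\tfrac12|u-y|_0^2-\la u,y^*\ra
\]
on $E$. The optimality condition says that $x^*:=y^*-(x-y)$ belongs to $J(x)$. For this pair, \eqref{eqrel} reads $-|x-y|_0^2\geq0$. Therefore $(y,y^*)=(x,x^*)\in\Gamma_E$.
\end{proof}

We can now find points of $\Gamma_E$ with prescribed values of $B$ and $Q$.

\begin{prp}\label{prpkey}
Let $E$ be a finite-dimensional normed space. Let $W$ be a linear subspace of $E\times E^*$ such that $Q\geq0$ on $W$ and $\dim W<\dim E$. For all $w\in W$ and $s\geq0$, there exists $z\in\Gamma_E$ such that
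\[
Q(z)=Q(w)+s\qquad\text{and}\qquad B(z,v)=B(w,v)\ \text{ for all }v\in W.
\]
\end{prp}

\begin{proof}
Let $n=\dim E$, and identify $E^*$ with $E$ as in the previous proof. The formula
\[
Q(x,x^*)=\tfrac14\big(|x+x^*|_0^2-|x-x^*|_0^2\big)
\]
shows that $Q$ is non-degenerate, of signature $(n,n)$.

Assume first that $Q$ is positive definite on $W$. Then $E\times E^*=W\oplus W^\perp$, and $Q$ has signature $(n-\dim W,\,n)$ on $W^\perp$. Choose an orthogonal decomposition $W^\perp=P\oplus Z_-$, with $Q$ positive definite on $P$ and negative definite on $Z_-$. Since $\dim W<n$, there is a non-zero vector $e\in P$. Apply Lemma \ref{lemminty} with $Z_+=W\oplus P$, and put
\[
z(t)=w+te+T(w+te),\qquad t\geq0.
\]
This is a continuous path in $\Gamma_E$, and $z(t)-w\in W^\perp$ for all $t$. At $t=0$ we have
\[
Q(z(0))=Q(w)+Q(T(w))\leq Q(w).
\]
As $t\to\infty$, the component of $z(t)$ in $Z_+$ tends to infinity, so $Q(z(t))\to\infty$ by \eqref{eqcpt}. Hence $Q(z(t))=Q(w)+s$ for some $t\geq0$, and $z=z(t)$ is as required.

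In the general case, let $0<\epsilon<1$ and define $S_\epsilon(x,x^*)=(x+\epsilon x^*,\,x^*+\epsilon x)$. Then
\[
Q(S_\epsilon(x,x^*))=(1+\epsilon^2)\,Q(x,x^*)+\epsilon\big(|x|_0^2+|x^*|_0^2\big),
\]
so $Q$ is positive definite on $S_\epsilon(W)$. The first case provides $z_\epsilon\in\Gamma_E$ such that
\[
Q(z_\epsilon)=Q(S_\epsilon w)+s\quad\text{and}\quad
B(z_\epsilon,S_\epsilon v)=B(S_\epsilon w,S_\epsilon v)\ \text{ for all }v\in W.
\]
The numbers $Q(z_\epsilon)$ are bounded. By \eqref{eqcpt}, the points $z_\epsilon$ converge to some $z\in\Gamma_E$ along a sequence $\epsilon\to0$. Since $S_\epsilon$ tends to the identity, $z$ satisfies both conditions.
\end{proof}

\section{\textsc{Mazur maps with values in $X$}}

Repeated use of Proposition \ref{prpkey} reproduces any countable Gram matrix inside $\Gamma_X$. As $Q$ is allowed to be degenerate on $W$, we can impose orthogonality relations at the same time. No convexity assumption is needed at this stage.

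\begin{prp}\label{prpseq}
Let $X$ be an infinite-dimensional Banach space. Let $(h_i)_{i\geq1}$ be a sequence in $\ell_2$ and $(k_i)_{i\geq1}$ a sequence in $\Z$. There exist $z_i=(x_i,x_i^*)\in\Gamma_X$, $i\geq1$, such that for all $i,j$:
\begin{itemize}
\item[{\rm(a)}] if $k_i=k_j$, then $B(z_i,z_j)=(h_i|h_j)$;
\item[{\rm(b)}] if $k_i>k_j$, then $\la x_i,x_j^*\ra=0$.
\end{itemize}
\end{prp}

\begin{proof}
Let $n\geq1$, and suppose that $z_1,\dots,z_{n-1}$ have been chosen and satisfy (a) and (b). Split $\{1,\dots,n-1\}$ into the sets
\[
I_-=\{i:k_i<k_n\},\qquad I_0=\{i:k_i=k_n\},\qquad I_+=\{i:k_i>k_n\}.
\]
Let $E$ be an $n$-dimensional subspace of $X$ containing $x_1,\dots,x_{n-1}$. By restricting the functionals $x_i^*$ to $E$, we view $z_1,\dots,z_{n-1}$ as elements of $E\times E^*$. This changes none of the numbers $\la x_i,x_j^*\ra$. Let $W\subset E\times E^*$ be spanned by the $n-1$ vectors
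\[
z_i\quad(i\in I_0),\qquad (x_i,0)\quad(i\in I_+),\qquad (0,x_i^*)\quad(i\in I_-).
\]

We claim that $Q\geq0$ on $W$. An element of $W$ has the form $(x+u,\,x^*+v^*)$, where
\[
(x,x^*)=\sum_{i\in I_0}t_iz_i,\qquad u\in\operatorname{span}\{x_i:i\in I_+\},\qquad v^*\in\operatorname{span}\{x_i^*:i\in I_-\}.
\]
By (b), the three numbers $\la u,x^*\ra$, $\la x,v^*\ra$ and $\la u,v^*\ra$ vanish. By (a), it follows that
\[
Q(x+u,\,x^*+v^*)=\la x,x^*\ra=\Big|\sum_{i\in I_0}t_ih_i\Big|^2\geq0,
\]
which proves the claim.

Write $h_n=\sum_{j\in I_0}c_jh_j+h'$, where $h'$ is orthogonal to $h_j$ for all $j\in I_0$. Apply Proposition \ref{prpkey} to $W$, with
\[
w=\sum_{j\in I_0}c_jz_j\qquad\text{and}\qquad s=|h'|^2.
\]
We obtain a point $z=(y,y^*)\in\Gamma_E$. It satisfies
\[
Q(z)=\Big|\sum_{j\in I_0}c_jh_j\Big|^2+|h'|^2=|h_n|^2.
\]
Evaluating the identity $B(z,\cdot)=B(w,\cdot)$ on the generators of $W$, we also get
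\begin{align*}
B(z,z_i)&=\sum_{j\in I_0}c_j(h_j|h_i)=(h_n|h_i)&&\text{for }i\in I_0,\\
\la x_i,y^*\ra&=\sum_{j\in I_0}c_j\la x_i,x_j^*\ra=0&&\text{for }i\in I_+,\\
\la y,x_i^*\ra&=\sum_{j\in I_0}c_j\la x_j,x_i^*\ra=0&&\text{for }i\in I_-.
\end{align*}
Let $x_n=y$, and let $x_n^*\in X^*$ be a Hahn--Banach extension of $y^*$ with the same norm. Then $z_n=(x_n,x_n^*)$ belongs to $\Gamma_X$, and (a) and (b) hold for all $i,j\leq n$.
\end{proof}

Uniform convexity allows us to pass from a countable set to the whole of $\ell_2$.

\begin{cor}\label{cormazur}
Let $X$ be an infinite-dimensional $q$-uniformly convex Banach space, and let $\kappa$ be as in Lemma \ref{lemmon}. There exist maps $M_k:\ell_2\to X$ and $N_k:\ell_2\to X^*$, $k\in\Z$, such that for all $a,b\in\ell_2$ and $k\in\Z$:
\begin{itemize}
\item[{\rm(i)}] $\|M_k(a)\|^q=|a|^2$ and $N_k(a)\in J(M_k(a))$;
\item[{\rm(ii)}] $\la M_k(a)-M_k(b),\,N_k(a)-N_k(b)\ra=|a-b|^2$;
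\item[{\rm(iii)}] $\|M_k(a)-M_k(b)\|\leq\kappa^{-1/q}\,|a-b|^{2/q}$;
\item[{\rm(iv)}] $\la M_l(a),N_k(b)\ra=0$ for every $l>k$.
\end{itemize}
\end{cor}

\begin{proof}
Let $D$ be a countable dense subset of $\ell_2$, and let $(h_i,k_i)_{i\geq1}$ enumerate $D\times\Z$ without repetition. Take $z_i=(x_i,x_i^*)$ from Proposition \ref{prpseq}, and put
\[
M_{k_i}(h_i)=x_i,\qquad N_{k_i}(h_i)=x_i^*.
\]
By (a), we have $\|x_i\|^q=Q(z_i)=|h_i|^2$, and $Q(z_i-z_j)=|h_i-h_j|^2$ whenever $k_i=k_j$. So (i) and (ii) hold on $D$. On this set, (iii) follows from (ii) and Lemma \ref{lemmon}, and (iv) is condition (b).

By (iii), each $M_k$ extends continuously to $\ell_2$. The extension satisfies (iii) and the first half of (i). To extend $N_k$, fix a free ultrafilter $\mathcal U$ on the positive integers. For each $a\in\ell_2$, choose a sequence $(a_n)$ in $D$ converging to $a$, constant if $a\in D$. The sequence $(N_k(a_n))_n$ is bounded by (i), and we let $N_k(a)$ be its weak$^*$ limit along $\mathcal U$.

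Since $M_l(a_n)\to M_l(a)$ in norm, we have
\[
\la M_l(a),N_k(b)\ra=\lim_{\mathcal U}\la M_l(a_n),N_k(b_n)\ra
\]
for all $a,b\in\ell_2$ and $k,l\in\Z$. This gives (ii) and (iv), as well as $\la M_k(a),N_k(a)\ra=\|M_k(a)\|^q$. Finally, $\|N_k(a)\|\leq\|M_k(a)\|^{q-1}$, because the dual norm is weak$^*$ lower semicontinuous. Hence $N_k(a)\in J(M_k(a))$.
\end{proof}

\begin{rem}
By (i), each $M_k$ maps the unit sphere of $\ell_2$ into the unit sphere of $X$. For unit vectors $a$ and $b$, conditions (ii) and (iii) give
\[
\tfrac12|a-b|^2\leq\|M_k(a)-M_k(b)\|\leq\kappa^{-1/q}|a-b|^{2/q}.
\]
So $M_k$ is a uniform embedding of one sphere into the other. Unlike the classical Mazur map, it is not claimed to be onto.

For comparison, the classical map $M_{2,q}(a)=\operatorname{sign}(a)|a|^{2/q}$ from $L_2$ to $L_q$ satisfies (i) exactly and (ii) up to constants, with $N=M_{2,q'}$ and $1/q+1/q'=1$.
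\end{rem}

\section{\textsc{Proof of Theorems \ref{thm1} and \ref{thm2}}}

A map as in Theorem \ref{thm2} is both a coarse and a uniform embedding, and it remains so for any equivalent norm on $X$. By Pisier's renorming theorem, it is therefore enough to prove Theorem \ref{thm2}. Let $X$ be infinite-dimensional and $q$-uniformly convex, let $0<\alpha<2/q$, and set
\[
\beta=\frac{2}{q\alpha}>1.
\]

The kernel $e^{-|a-b|^2}$ is continuous and positive definite on $\ell_2$ \cite{Sc}. Hence there is a map $\gamma$ from $\ell_2$ to the unit sphere of $\ell_2$ such that $(\gamma(a)|\gamma(b))=e^{-|a-b|^2}$. It satisfies
\begin{equation}\label{eqgauss}
|\gamma(a)-\gamma(b)|^2=2\big(1-e^{-|a-b|^2}\big)\leq2|a-b|^2.
\end{equation}
Let $M_k$ and $N_k$ be the maps of Corollary \ref{cormazur}. For $k\in\Z$ and $a\in\ell_2$, put
\[
r_k=9^{k/\alpha},\qquad \varphi_k(a)=M_k\big(\gamma(a/r_k)\big),\qquad \psi_k(a)=N_k\big(\gamma(a/r_k)\big).
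\]
By (i), the vectors $\varphi_k(a)\in X$ and $\psi_k(a)\in X^*$ have norm one. We define
\[
f(a)=\sum_{k\in\Z}9^k\big(\varphi_k(a)-\varphi_k(0)\big).
\]
Fix $a\neq b$ in $\ell_2$. Let $t=|a-b|$, and let $m\in\Z$ be such that $r_m\leq t<r_{m+1}$. Equivalently,
\[
9^m\leq t^\alpha<9^{m+1}.
\]

We begin with the upper bound. Put $C_0=(2/\kappa)^{1/q}$. By (iii) and \eqref{eqgauss},
\[
\|\varphi_k(a)-\varphi_k(b)\|\leq C_0\,(t/r_k)^{2/q}\leq C_0\,9^{(m+1-k)\beta}.
\]
We use this estimate for $k>m$, and the trivial bound $2$ for $k\leq m$. This yields
\begin{align*}
\sum_{k\in\Z}9^k\|\varphi_k(a)-\varphi_k(b)\|
&\leq2\sum_{k\leq m}9^k+C_0\,9^{m+1}\sum_{j\geq0}9^{(1-\beta)j}\\
&\leq\Big(\frac94+\frac{9\,C_0}{1-9^{1-\beta}}\Big)\,t^\alpha=:C_1t^\alpha.
\end{align*}
The case $b=0$ shows that the series defining $f$ converges absolutely. In general, we obtain
\[
\|f(a)-f(b)\|\leq C_1\,|a-b|^\alpha.
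\]

For the lower bound, we evaluate the functional $\xi=\psi_m(a)-\psi_m(b)$, which has norm at most $2$, on $f(a)-f(b)$. The terms with $k>m$ vanish by (iv). For $k=m$, condition (ii) and \eqref{eqgauss} give
\[
\la\varphi_m(a)-\varphi_m(b),\xi\ra=2\big(1-e^{-(t/r_m)^2}\big)\geq2(1-e^{-1})\geq1.
\]
For $k<m$, we have $|\la\varphi_k(a)-\varphi_k(b),\xi\ra|\leq4$. Therefore
\[
2\,\|f(a)-f(b)\|\geq\la f(a)-f(b),\xi\ra\geq9^m-4\sum_{k<m}9^k=\frac{9^m}{2}\geq\frac{t^\alpha}{18}.
\]
So the map $36f$ satisfies the conclusion of Theorem \ref{thm2}, with $C=36\,C_1$. \qed

\begin{rem}
The strict inequality $\alpha<2/q$ cannot be dropped from Theorem \ref{thm2}. Indeed, for $1<p<2$ the space $\ell_p$ is $2$-uniformly convex \cite{BCL}. It contains no bi-Lipschitz copy of $\ell_2$, since differentiation would produce a linear copy (see \cite[Chapter 7]{BL}).
\end{rem}

\begin{rem}
Our argument does not decide whether $\ell_2$ embeds coarsely into every infinite-dimensional Banach space of finite cotype. By Theorem \ref{thm1} and \cite{Os}, a counterexample could contain neither an infinite-dimensional superreflexive subspace nor an unconditional basic sequence.
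\end{rem}

\section{\textsc{Quotients of subspaces of $X\oplus_2X^*$}}

Milman's theorem \cite{Mil} finds an almost Euclidean quotient of a subspace, of proportional dimension, in every finite-dimensional normed space. In infinite dimensions, $\ell_2$ need not be a quotient of a subspace of $X$, as the spaces $\ell_p$ with $2<p<\infty$ show. Theorem \ref{thm3} says that adding the dual space removes the obstruction. It follows directly from Proposition \ref{prpseq}.

\begin{proof}[Proof of Theorem \ref{thm3}]
Apply Proposition \ref{prpseq} with $q=2$, a dense sequence $(h_i)$ in $\ell_2$, and $k_i=0$ for all $i$. Let $Y$ be the closed linear span of the vectors $z_i$ in $X\oplus_2X^*$. For a finite sum $z=\sum t_iz_i=(x,x^*)$, condition (a) gives
\[
2\,\Big|\sum t_ih_i\Big|^2=2\la x,x^*\ra\leq\|x\|^2+\|x^*\|^2=\|z\|^2.
\]
Hence there is a well-defined linear contraction $U:Y\to\ell_2$ with $Uz_i=\sqrt2\,h_i$.

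Since $z_i\in\Gamma_X$ and $Q(z_i)=|h_i|^2$, we have $\|x_i\|=\|x_i^*\|=|h_i|$, and so $\|z_i\|=|Uz_i|$. It follows that $U$ maps the open unit ball of $Y$ onto a dense subset of the open unit ball of $\ell_2$. As $Y$ is complete, successive approximation shows that the image is the whole open ball. Thus $U$ induces a linear isometry from $Y/\ker U$ onto $\ell_2$.
\end{proof}

\end{document}
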